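# On the singular sets of positively curved Eschenburg orbifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine exactly which orders of local groups occur at the six vertices of an Eschenburg 6-orbifold with a positively curved Eschenburg metric. This gives a sharp quadratic bound between the two parity classes of vertices, whose first case is a theorem of Wulle and Zarei. We then show that their restrictions fail for general metrics. Every Eschenburg orbifold whose singular set lies in one of the nine distinguished spheres admits positive sectional curvature, including the two with a single singular point. The method also gives a positively curved metric on the Eschenburg 7-manifold $E_0$.

## 1. Introduction

Most classical examples of positively curved manifolds are quotients of compact Lie groups. Orbifold quotients are more plentiful, and they carry an additional invariant, the singular set. It is natural to ask how far positive curvature constrains it.

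We study this question for the Eschenburg 6-orbifolds of Florit and Ziller [FZ]. Take points $P_i=(p_i,a_i)$ and $Q_j=(q_j,b_j)$ of $\mathbb Z^2$, $1\le i,j\le 3$, with $\sum P_i=\sum Q_j$. Let $T^2$ act on $\mathrm{SU}(3)$ by multiplying the entry $g_{ij}$ by the character
$$w_{ij}=P_i-Q_j .$$
We always assume that the action is effective and almost free, and write $\mathcal O=\mathcal O^{a,b}_{p,q}$ for the quotient. Its singular set lies in the union of nine spheres $\mathbb S^2_{ij}$ and six vertices $\ast_\sigma$, $\sigma\in S_3$. The sphere $\mathbb S^2_{ij}$ joins the two vertices with $\sigma(i)=j$. A vertex is even or odd according to the sign of $\sigma$. An *Eschenburg metric* is induced by a Cheeger deformation of $\mathrm{SU}(3)$ along a standard $\mathrm U(2)$, on either side [Es].

Florit and Ziller asked whether a positively curved Eschenburg 7-manifold can have an isometric circle quotient with exactly one singular point. After further work of Yeroshkin [Ye], Wulle and Zarei answered this negatively for Eschenburg metrics.

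**Theorem** [WZ, Theorem 1]**.** *Let $\mathcal O$ have a positively curved Eschenburg metric and non-empty singular set. Then there are singular vertices of both parities. If there are only two singular vertices, the singular set is a sphere with constant local group.*

Our first result gives a necessary and sufficient condition on the orders of the local groups. For a triple $x$ put
$$D(x)=x_0^2+x_1^2+x_2^2-2(x_0x_1+x_1x_2+x_2x_0).$$

**Theorem A.**

1. *Two triples of positive integers are the orders of the local groups at the even and the odd vertices of an Eschenburg orbifold with a positively curved Eschenburg metric if and only if the following holds. The six numbers have greatest common divisor $1$, and they can be given signs so that the resulting triples $x,y$ satisfy $D(x)=D(y)$ and*
$$\min_{m\ne m'}x_mx_{m'}<\max_{n\ne n'}y_ny_{n'},\qquad \min_{n\ne n'}y_ny_{n'}<\max_{m\ne m'}x_mx_{m'}.\tag{1.1}$$
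2. *For such an orbifold, the largest orders $N_{\rm ev}$ and $N_{\rm odd}$ at even and odd vertices satisfy*
$$N_{\rm odd}\le \tfrac54N_{\rm ev}^2,\qquad N_{\rm ev}\le\tfrac54N_{\rm odd}^2 .$$
*Equality occurs in the first bound for every even value of $N_{\rm ev}$.*

The case $N_{\rm ev}=1$ is the parity statement of [WZ]. More generally, the orders in one parity class leave only finitely many positively curved possibilities. Without the curvature assumption there is no bound, as $x=(1,1,1)$, $y=(1,k^2-k+1,k^2+k+1)$ shows.

One would like to remove the hypothesis that the metric is an Eschenburg metric. Our main result shows that this is impossible.

**Theorem B.** *Every Eschenburg 6-orbifold whose singular set is contained in one sphere $\mathbb S^2_{ij}$ admits a Riemannian metric of positive sectional curvature.*

For example, take
$$p=(0,1,1),\quad q=(0,0,2),\quad a=(0,0,f),\quad b=(1,-1,f).$$
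For $f=1$ and $f=3$ the quotient has exactly one singular point, with local group $\mathbb Z_3$ and $\mathbb Z_5$ respectively. For odd $f\ge5$ it has exactly two singular points, of orders $f-2$ and $f+2$. Thus both assertions of [WZ, Theorem 1] fail for general positively curved metrics on the same orbifolds.

These examples are circle quotients of $E_0=\mathrm{SU}(3)/\!/S^1$, where the circle has weights $(1,1,0)$ and $(0,0,2)$. Kerin [Ke] showed that $E_0$ is almost positively curved.

**Theorem C.** *The manifold $E_0$ admits a metric of positive sectional curvature.*

Since $H^4(E_0;\mathbb Z)=0$, it is not homotopy equivalent to an Eschenburg space with a positively curved Eschenburg metric [FZ, §1]. We have not found Theorem C in the literature.

Two questions remain open. We do not know whether *all* Eschenburg 6-orbifolds admit positive curvature. We also do not know whether the metric in Theorem C can be made invariant under one of the circles above. So the seven-dimensional question of Florit and Ziller is not settled here for arbitrary metrics.

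The proof of Theorem A rests on the observation that the six signed orders are Plücker coordinates of the torus. We combine this with the triangle criterion of [WZ]. The form $D$ is the discriminant familiar from Conway's topograph [Co].

For Theorems B and C we tilt a circle of the acting torus to a nearby, possibly irrational, flow with positive transverse curvature. This metric can be glued in wherever the circle bundle is trivial near the zero-curvature locus. The work lies in first shrinking that locus.

For $E_0$, a diagonal Cheeger deformation like Müter's on $S^2\times S^2$ [Mü] suffices. For the orbifolds we start from a two-sided deformation as in Wilking [Wi] and perturb it to second order. Perturbations along flat tori were used by Brendle and Hung [BH] and by Guo, Fang and Lu [GFL]. Ottenburger [Ot] obtains a dominant determinant term from a Codazzi tensor and a short circle. Our perturbation uses the same mechanism, with a circle action that has fixed points. Adding squares of non-Killing fields to a dual metric also appears in [DHZ]. No result of these preprints is used below.

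Section 2 introduces the signed orders, and Section 3 expresses the curvature condition in them. Section 4 proves Theorem A. Section 5 proves Theorems C and B.

## 2. The signed orders of an Eschenburg 6-orbifold

### 2.1. Basic properties

We recall the following from [FZ] and [WZ, §2]. Put $l_\sigma=\det(w_{1\sigma(1)},w_{2\sigma(2)})$. The action is almost free exactly when all $l_\sigma\neq0$, and the local group at $\ast_\sigma$ then has order $|l_\sigma|$. The local group along a sphere is contained in those at its two vertices.

The following operations give equivalent orbifolds: translating all six points, applying $\mathrm{GL}_2(\mathbb Z)$, permuting the $P_i$ or the $Q_j$, and exchanging $P$ with $Q$.

Read all indices modulo $3$. Let $x_m$ be $l_\sigma$ for the even permutation $i\mapsto i+m$, and let $y_n$ be $l_\sigma$ for the odd permutation $i\mapsto n-i$. Cyclic relabellings shift $x$ and $y$ independently. The substitution $Q_j\mapsto Q_{-j}$, the exchange of $P$ and $Q$, and a reflection of the plane send $(x_m,y_n)$ respectively to
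$$(y_{-m},x_{-n}),\qquad (x_{-m},-y_n),\qquad(-x_m,-y_n).\tag{2.1}$$

### 2.2. The Plücker relation

Put $s_x=\sum x_m$, $s_y=\sum y_n$, $u_m=s_x-2x_m$ and $v_n=s_y-2y_n$. Then $\sum u_m=s_x$, and
$$u_m^2=D(x)+4x_{m+1}x_{m-1},\qquad \sigma_2(u)=-D(x),\qquad u_{m+1}+u_{m-1}=2x_m,\tag{2.2}$$
where $\sigma_2$ is the second elementary symmetric function. The same identities hold for $v$ and $y$.

**Proposition 2.1.** *A pair $(x,y)$ of triples of non-zero integers comes from an Eschenburg orbifold if and only if $D(x)=D(y)$ and the six entries have greatest common divisor $1$. The pair determines the orbifold up to equivalence.*

*Proof.* Up to translation, the six points correspond bijectively to the four integer vectors $A=w_{11}$, $B=w_{22}$, $C=w_{12}$, $E=w_{23}$. We have $w_{21}=A+B-C$ and $w_{13}=C+E-B$. Writing $[AB]=\det(A,B)$, we obtain
$$x=\big([AB],\ [CE],\ [AB]+[CE]-[AC]-[AE]-[BE]\big),$$
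$$y=\big(-[AC]-[BC],\ -[BC]-[BE],\ [AE]\big).$$
Hence $u_2=[AC]+[AE]+[BE]$ and $v_0=[AC]+[AE]-[BE]$. By (2.2),
$$D(x)-D(y)=-4\big([AB][CE]-[AC][BE]+[AE][BC]\big).$$
So $D(x)=D(y)$ is the Plücker relation.

Conversely, this relation forces $u_2\equiv v_0\pmod 2$, so the six brackets can be recovered from $(x,y)$ as integers. Applying this to $(x,y)$ divided by a common factor shows that the brackets and the entries of $(x,y)$ have the same greatest common divisor. The action is effective exactly when this divisor is $1$. Finally, a primitive solution of the Plücker relation is the list of minors of an integer $2\times4$ matrix, unique up to $\mathrm{SL}_2(\mathbb Z)$. ∎

In particular, every Eschenburg orbifold satisfies
$$\sigma_2(u)=\sigma_2(v),\qquad \sum u_m^2-\sum v_n^2=s_x^2-s_y^2.\tag{2.3}$$
Moreover, no two entries of $u$, or of $v$, have sum zero.

## 3. An arithmetic form of the positive curvature condition

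Let $\Delta_P$ and $\Delta_Q$ be the convex hulls of the $P_i$ and of the $Q_j$. By [WZ, Corollary 3.9], $\mathcal O$ has a positively curved Eschenburg metric if and only if an edge of one triangle is disjoint from the other triangle.

Call a triple $t$ *separating* if $t_0t_1t_2\ne0$ and $(t_0+t_1+t_2)\,t_0t_1t_2\ge0$. For a triple with positive sum, this means that all entries are positive or two are negative.

**Proposition 3.1.** *Consider the six triples*
$$(u_m+v_{\pi(m)})_m\quad(\pi\text{ even}),\qquad (u_m-v_{\pi(m)})_m\quad(\pi\text{ odd}).$$
*If one of them is separating, then $\mathcal O$ has a positively curved Eschenburg metric. The converse holds if $s_x^2\ne s_y^2$.*

*Proof.* Given $i,j$, put $m=j-i$ and $n=j+i$. The three weights belonging to a permutation have sum zero, so
$$x_m+y_n=\det(w_{ij},P_{i+1}-P_{i-1}),\qquad x_m-y_n=\det(w_{ij},Q_{j-1}-Q_{j+1}).$$
Sum the first identity over $j$. It follows that the affine function
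$$\phi_i(z)=2\det(z-P_{i-1},P_{i+1}-P_{i-1}),$$
which vanishes at $P_{i\pm1}$, equals $s_x+s_y$ at $P_i$. Its value at $Q_j$ is therefore $u_m+v_n$. Likewise there is an affine function that vanishes at $Q_{j\pm1}$, equals $s_x-s_y$ at $Q_j$, and equals $u_m-v_n$ at $P_i$. The six triples are the values of these six functions at the vertices of the other triangle.

Suppose that the triple of $\phi_i$ is separating, with sum $s$. After changing sign, $s\ge0$ and $\phi_i(\Delta_P)=[0,s]$. If all three values are positive, the edge $[P_{i-1},P_{i+1}]$ misses $\Delta_Q$. Otherwise two values are negative, or $s=0$ and two values are positive. The corresponding edge of $\Delta_Q$ then misses $\Delta_P$. The other three triples are treated symmetrically.

Conversely, let $s_x^2\ne s_y^2$, so that both triangles are non-degenerate. Suppose that an edge of $\Delta_Q$ misses $\Delta_P$. Apply the separating axis theorem [WZ, Theorem 3.6] to this segment and $\Delta_P$. Either $\Delta_P$ lies strictly on one side of the line through the segment, or the segment lies strictly on the outer side of an edge of $\Delta_P$. Each case gives a separating triple. ∎

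**Corollary 3.2.** *If $y_n=x_{-n}$ for all $n$, then $\mathcal O$ has a positively curved Eschenburg metric.*

*Proof.* Up to order, the triples with $\pi$ even are $(2u_m,2x_m,2x_m)$, with sum $2s_x$. Since $\sum u_m=s_x$ and $u\neq0$, some $u_m\ne0$ satisfies $s_xu_m\ge0$. ∎

## 4. Proof of Theorem A

### 4.1. Proof of Theorem A, Part 1

By (2.2), condition (1.1) is equivalent to
$$\min|u_m|<\max|v_n|\quad\text{and}\quad\min|v_n|<\max|u_m|.\tag{4.1}$$
In this subsection we list the entries in decreasing order, as $u_1\ge u_2\ge u_3$ and $v_1\ge v_2\ge v_3$.

*Necessity.* Suppose that (4.1) fails, say $\min|u_m|\ge\mu:=\max|v_n|$. Then $s_x^2\ge s_y^2$ by (2.3).

If equality holds, all $|u_m|$ and $|v_n|$ agree. Then $u$ and $v$ are constant, and all six orders are $1$. These orders satisfy the condition of the theorem with the signs $x=y=(1,1,-1)$.

Otherwise we may assume $s_x>|s_y|$. Since $\sigma_2$ is affine in each variable, $-\mu^2\le\sigma_2(v)\le3\mu^2$. If $u_3>0$, then (2.3) forces $u=\pm v=(\mu,\mu,\mu)$, contrary to $s_x>|s_y|$. If $u_2<0$, then
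$$\sigma_2(u)=(u_1+u_3)(u_2+u_3)-u_3^2<-\mu^2,$$
which is also impossible. Hence $u_2\ge\mu$ and $u_3\le-\mu$. Every triple in Proposition 3.1 then has positive sum, two non-negative entries and one non-positive entry. None is separating, so no Eschenburg metric is positively curved.

*Sufficiency.* By Proposition 2.1, both $(x,y)$ and $(x,-y)$ define orbifolds, and these have the same orders. It therefore suffices to find a separating triple among all twelve triples $(u_m\pm v_{\pi(m)})_m$. We may exchange $u$ and $v$ and change the sign of either, so assume $s_x\ge|s_y|$.

If $s_x=|s_y|$, arrange $s_x=s_y$. A triple $(u_m-v_{\pi(m)})_m$ is separating unless it has a zero entry. If all six have one, the Frobenius–König theorem gives a zero block of size $2\times2$, $1\times3$ or $3\times1$ in the array $(u_m-v_n)$. With (2.3), this implies that $u$ and $v$ agree up to order. The proof of Corollary 3.2 then applies.

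Now let $s_x>|s_y|$, so that all twelve triples have positive sum. Arrange $v_1=\max|v_n|$. Then $v_3>-v_1$.

* If $u_2\ge v_1$, then $|u_3|<v_1$ by (4.1). Thus $t=(u_1+v_3,\,u_2+v_2,\,u_3+v_1)$ is positive.
* If $u_2<v_1$ and $u_3<v_2$, then $(u_1-v_3,\,u_2-v_1,\,u_3-v_2)$ has two negative entries.

In the remaining cases, $v_3\le v_2\le u_3\le u_2<v_1$.

* If $u_2+v_2>0$, then $t$ is positive unless $0<u_1\le-v_3$. In that event $\sum u_m^2>\sum v_n^2$ gives $u_3>|v_2|$. Then $\sigma_2(u)>0>(v_1+v_2)(v_2+v_3)-v_2^2=\sigma_2(v)$, a contradiction.
* If $u_2+v_2\le0$, then $|u_2|,|u_3|\le|v_2|\le|v_3|$, so $u_1>v_1$. For $u_2+u_3<0$, the triple $(u_1+v_1,\,u_2+v_3,\,u_3+v_2)$ has two negative entries. For $u_2+u_3>0$, the triple $(u_1-v_1,\,u_2-v_2,\,u_3-v_3)$ is positive. ∎

### 4.2. Proof of Theorem A, Part 2

Return to cyclic indices. Let $t_0=\max_{m\neq m'} x_mx_{m'}$, and choose $n$ with $t=y_{n+1}y_{n-1}<t_0$. Put $\nu=|v_n|$ and $U=\max|u_m|$. Then
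$$\nu^2=D+4t,\qquad U^2=D+4t_0,\qquad |y_n|\le|y_{n+1}+y_{n-1}|+\nu .$$
In particular $\nu\le U-2$. If $t>0$, then $|y_{n\pm1}|\le t$ and
$$|y_n|\le t+1+\nu=t_0-\tfrac14U^2+\tfrac14(\nu+2)^2\le t_0 .$$
If $t<0$, then $|y_{n\pm1}|\le|t|\le D/4$ and
$$|y_n|\le|t|-1+\nu=\tfrac14D-\tfrac14(\nu-2)^2\le \tfrac14D.$$
Since $t_0\le N_{\rm ev}^2$ and $D(x)\le5N_{\rm ev}^2$, the first bound follows. The second is symmetric.

For even $N$, put $L=5N^2/4$. The triples $x=(N,N,-N)$ and $y=(1,-L,1-L)$ satisfy the conditions of Part 1 and give equality. ∎

### 4.3. Singular sets contained in one sphere

For $\delta=\pm1$ and $f\ge1$, define $\mathcal O(\delta,f)$ by
$$P_1=(0,0),\quad P_2=(1,0),\quad P_3=(\delta,f),\qquad Q_1=(0,1),\quad Q_2=(0,-1),\quad Q_3=(1+\delta,f).$$
Its signed orders are $x=(1,\delta,f+1+\delta)$ and $y=(-1,f-1-\delta,-\delta)$. The examples in the introduction are the $\mathcal O(1,f)$.

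The next statement is a condensed form of [WZ, Corollaries 4.7 and 4.8]. We include a short proof.

**Proposition 4.1.** *If the singular set of $\mathcal O$ lies in one sphere, then one of the following holds:*

* *$\mathcal O$ has a positively curved Eschenburg metric;*
* *$\mathcal O$ is equivalent to $\mathcal O(1,f)$ with $f\ne2$;*
* *$\mathcal O$ is equivalent to $\mathcal O(-1,f)$ with $f\ge2$.*

*Proof.* After cyclic shifts, $x_1,x_2,y_1,y_2\in\{\pm1\}$. We have $D(x)=(x_0-2x_1)^2-4$ if $x_1=x_2$, and $D(x)=x_0^2+4$ if $x_1=-x_2$.

If $x_1=x_2$ and $y_1=-y_2$, then two squares differ by $8$, so $y_0=\pm1$. A shift then makes $y_1=y_2$. By symmetry, two cases remain.

Suppose $x_1=x_2$ and $y_1=y_2$. The moves (2.1) change the signs of $x$ and $y$ separately, so we may assume that these four entries are $1$. If $x_0=y_0$, Corollary 3.2 applies. Otherwise $\{x_0,y_0\}=\{2+f,2-f\}$, and we obtain $\mathcal O(1,f)$.

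Suppose $x_1=-x_2$ and $y_1=-y_2$. Then $y_n=\pm x_{\pm n}$, and by (2.1) we may take the first sign positive. If $y_n=x_{-n}$, Corollary 3.2 applies. Otherwise (2.1) gives $x=y=(f,1,-1)$ with $f\ge1$, which is $\mathcal O(-1,f)$. For $f=1$, a shift leads back to Corollary 3.2. ∎

## 5. Positive curvature beyond Eschenburg metrics

### 5.1. Preliminaries on metric deformations

We specify a metric $h$ by its dual form $h^{-1}$ on covectors. If $\alpha,\beta$ are covectors with duals $A,B$, put $k_h(\alpha,\beta)=h(R(A,B)B,A)$. A plane of covectors is *horizontal* for a set of vector fields if it annihilates them. This notion does not depend on $h$.

Suppose that a group with a bi-invariant metric acts isometrically, with moment map $m$. By O'Neill's formula, the Cheeger deformation $h^{-1}+|m|^2$ satisfies [Ch]
$$k\ge k_h+\tfrac14\big|[m(\alpha),m(\beta)]\big|^2.\tag{5.1}$$

**Lemma 5.1 (Tilting).** *Let a torus $T=S^1\times T'$ act isometrically and almost freely on a closed Riemannian manifold $G$, and let $V$ generate $S^1$. Let $\Omega$ be an invariant open set containing the base points of all $T$-horizontal planes of non-positive curvature. Suppose that $\Omega$ carries*

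1. *a $T$-invariant Killing field $\widetilde V$ such that, for all small $\eta>0$, every plane over $\Omega$ that is horizontal for $V+\eta\widetilde V$ and $T'$ has positive curvature;*
2. *a nowhere vanishing smooth complex function $\Xi$ that is $T'$-invariant and has weight $-1$ under $S^1$.*

*Then $G/T$ admits a metric of positive sectional curvature.*

*Proof.* The hypersurface $L=\{\Xi\in\mathbb R_{>0}\}$ meets each $S^1$-orbit of $\Omega$ once and transversally. Thus $L/T'=\Omega/T$. The base points in the statement form a compact set. Choose an invariant function $0\le\varrho\le1$ that equals $1$ near this set and has compact support in $\Omega$.

For small $\eta$, the field $V+\eta\widetilde V$ is transverse to $L$ near the support of $\varrho$. Together with $T'$ it generates a Riemannian foliation, whose transverse metric defines a metric $\bar h_\eta$ on that part of $L/T'$. For $\eta>0$, this metric is positively curved by O'Neill's formula. As $\eta\to0$, it converges smoothly to the quotient metric $\bar h_0$.

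The metric $\bar h_0+\varrho(\bar h_\eta-\bar h_0)$ is positively curved in the interior of $\{\varrho=1\}$. On the compact complement, $\bar h_0$ is positively curved, so the same holds for the new metric when $\eta$ is small. ∎

**Lemma 5.2.** *Let $U$ be a vector field, $\Lambda>0$, and $\tilde h^{-1}=h^{-1}+\Lambda U\otimes U$. Put $S=\frac12\mathcal L_Uh$ and $N=\alpha(U)B-\beta(U)A$, where $A,B$ are the $h$-duals of $\alpha,\beta$. Then $k_{\tilde h}(\alpha,\beta)\ge\kappa(\alpha,\beta)$, where*
$$\begin{aligned}\kappa={}&k_h+\Lambda\big(S(A,B)^2-S(A,A)S(B,B)\big)-2\Lambda\,d^\nabla S(A,B,N)\\&+\Lambda^2\big(|SN|^2-(\mathcal L_US)(N,N)\big)\end{aligned}\tag{5.2}$$
*and $d^\nabla S(A,B,N)=(\nabla_AS)(B,N)-(\nabla_BS)(A,N)$.*

*Proof.* Let $\phi_t$ be the flow of $\sqrt\Lambda\,U$, and give $G\times\mathbb R$ the metric $\phi_t^*h+dt^2$. The map $(g,t)\mapsto\phi_t(g)$ is a Riemannian submersion onto $(G,\tilde h)$. At $t=0$, the horizontal lifts have wedge product $A\wedge B+\sqrt\Lambda\,\partial_t\wedge N$. The Gauss, Codazzi and Riccati equations for the slice $t=0$ show that its curvature is (5.2). Now apply O'Neill's formula. ∎

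**Lemma 5.3.** *At a pair of vectors tangent to a totally geodesic flat surface, the function $(A,B)\mapsto R(A,B,B,A)$ vanishes together with its differential.*

*Proof.* Along the surface, $R$ vanishes whenever three arguments are tangent. This gives the value and the fibre derivatives. The second Bianchi identity expresses $(\nabla_\nu R)(A,B,B,A)$ through tangential derivatives of such components, so it vanishes too. ∎

From now on $G=\mathrm{SU}(3)$ and $K=\mathrm S(\mathrm U(2)\times \mathrm U(1))$. Equip the traceless Hermitian matrices with the product $\frac12\operatorname{tr}(AB)$. Split them as $\mathfrak k\oplus\mathfrak p$, into block-diagonal and off-diagonal parts.

At $g\in G$, such a matrix $Z$ denotes both the vector $igZ$ and its dual covector for the bi-invariant metric. Put $Z'=gZg^{-1}$. The generator $V_{p,q}$ of the circle with weights $p,q$ satisfies
$$Z(V_{p,q})=\tfrac12\sum_i\big(p_iZ'_{ii}-q_iZ_{ii}\big).$$

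Write $z^{(i)}$ for the coordinates of $z\in\mathbb C^3$. For a unit vector $z$ put $Y_z=3zz^*-I$. A plane of commuting matrices is diagonal in a unitary frame $(z_1,z_2,z_3)$. It has the basis $X=z_2z_2^*-z_3z_3^*$ and $Y=Y_{z_1}$, and
$$|[X_{\mathfrak k},Y_{\mathfrak k}]|=\mathrm{const}\cdot\big|z_1^{(3)}z_2^{(3)}z_3^{(3)}\big|\tag{5.3}$$
with a positive constant. Indeed, let $\check z_i$ be the projection of $z_i$ to $\mathbb C^2$. The commutator is $6[\check z_2\check z_2^*,\check z_1\check z_1^*]$, whose norm is proportional to $|\check z_1^*\check z_2|\,|\det(\check z_1,\check z_2)|$.

### 5.2. Proof of Theorem C

Let $V=V_{(1,1,0),(0,0,2)}$ and $\widetilde V=V_{0,(-1,-1,2)}$. Deform the bi-invariant metric first along $K$ acting on the right, and then along $\mathrm{SU}(2)\subset K$ acting by conjugation. The resulting dual metric is
$$|Z|^2+|Z_{\mathfrak k}|^2+|m(Z)|^2,\qquad m(Z)=(Z'-Z)_{\mathfrak{su}(2)} .$$
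It is non-negatively curved, and $V$ and $\widetilde V$ are commuting Killing fields.

By (5.1) and (5.3), a plane of zero curvature has a basis $X,Y_z$ with $z^{(3)}=0$, $Xz=0$ and $[m(X),m(Y_z)]=0$. We have
$$Y_z(V+\eta\widetilde V)=\tfrac32\big(1-|(gz)^{(3)}|^2+\eta\big).$$
So for $\eta>0$ no such plane is horizontal.

If the plane is horizontal for $V$, then $gz\in\mathbb Ce_3$. Hence $X'$ is a traceless matrix in the upper left block, and $X(V)=0$ gives $X_{33}=0$. It follows that $X\in\mathfrak p$ and $m(X)=X'$, while $m(Y_z)$ is a non-zero multiple of $2zz^*-I_2$. The commutator condition makes $X'$ a multiple of this matrix as well.

The vector $n=ge_3$ lies in $\mathbb C^2$, and $n^*X'n=X_{33}=0$. Therefore $|z^*n|^2=\frac12$. The third row of $g$ is a unit multiple of $z^*$. Hence the function
$$\Xi=g_{31}g_{13}+g_{32}g_{23}$$
satisfies $|\Xi|^2=\frac12$ at every such point. It has weight $-1$, so Lemma 5.1 applies on $\{\Xi\ne0\}$. ∎

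### 5.3. Proof of Theorem B

By Proposition 4.1 we may assume that $\mathcal O=\mathcal O(\delta,f)$, with $f\ge2$ if $\delta=-1$. Let $V_1,V_2$ generate the two circle factors of $T^2$.

**Strategy.** We construct a reference metric whose horizontal zero planes are tangent to an explicit family of flats. We then perturb it, keeping the horizontal curvature non-negative, so that these planes become positively curved on a suitable subset. The function $\Xi$ of Lemma 5.1 will vanish only inside that subset.

#### Step 1. The reference metric

Put $W=V_{(0,0,1),(0,0,1)}$ and $W'=V_{(1,1,-2),0}$. Both commute with the action of $K\times K$. For a constant $c$ chosen below, define
$$h_0^{-1}(Z,Z)=|Z|^2+|Z_{\mathfrak k}|^2+|Z'_{\mathfrak k}|^2+Z(W'+cW)^2 .$$
By (5.1), its curvature $k_0$ satisfies
$$4k_0(A,B)\ge|[A,B]|^2+|[A_{\mathfrak k},B_{\mathfrak k}]|^2+|[A'_{\mathfrak k},B'_{\mathfrak k}]|^2.\tag{5.4}$$

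Call a pair of covectors $(X,Y)$ at $g$ *radial* if $X,X'\in\mathfrak p$, $|X|=1$, and $Y=Y_z$ with $Xz=0$. Then $z$ and $gz$ are orthogonal to $e_3$, and
$$X(W)=Y(W)=X(W')=0,\qquad Y(W')=\tfrac32 .$$
Let $X_0=e_2e_3^*+e_3e_2^*$ and $Y_0=Y_{e_1}$. Since $K$ is transitive on the unit sphere of $\mathfrak p$, the radial pairs form a compact submanifold $\mathcal R$, parametrized by
$$g=\gamma'\exp(itX_0)\gamma,\qquad (X,Y)=\gamma^{-1}(X_0,Y_0)\gamma,\qquad\gamma,\gamma'\in K.\tag{5.5}$$

Put $\theta=\arccos|g_{33}|$. Where $\theta>0$, the line $\mathbb Cz$ is the orthogonal complement of $e_3$ and $g^{-1}e_3$. So $Y$ is a smooth one-form there, of constant $h_0$-length. Let $\omega$ be its unit multiple. Where $0<\theta<\pi/2$, we have $X=\pm d\theta$.

Let $E_1,E_2$ be the $h_0$-duals of $d\theta,\omega$. They are orthonormal, $E_1$ is the vector $\pm X$, and $E_2$ is a constant multiple of $3Y+\frac32(W'+cW)$.

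In the parametrization (5.5), the flow of $E_1$ translates $t$. The flow of the vector field $Y$ multiplies $\gamma$ on the left by $\exp(isY_0)$. The one-form $Y$ is
$$\tfrac1{2i}\operatorname{tr}\big(Y_0(\gamma'^{-1}d\gamma'+d\gamma\,\gamma^{-1})\big).$$
Hence $E_1$ and $E_2$ commute, and their flows preserve $d\theta$ and $\omega$. The Koszul formula gives $\nabla_{E_a}E_b=0$. So $E_1,E_2$ span a foliation of $\{0<\theta<\pi/2\}$ by totally geodesic flats.

More generally, let $h-h_0$ be a quadratic form in $d\theta$ and $\omega$ with variable coefficients. For $\nu\in\ker d\theta\cap\ker\omega$, the same formula gives the second fundamental form of the leaves:
$$h\big(\mathrm{II}(E_a,E_b),\nu\big)=-\tfrac12\,\nu\big(h(E_a,E_b)\big).\tag{5.6}$$

Write $\hat g_{ij}=g_{ij}/|g_{ij}|$ and put
$$\chi'=\hat g_{23}^{\,\delta(f-1)}\,\hat g_{31}^{\,\delta f},\qquad\chi=\hat g_{33}\,\chi',\qquad\psi=\operatorname{Im}\chi,\qquad\tilde\psi=-\delta\operatorname{Re}\chi .$$
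The weights $w_{33}=(-1,0)$, $w_{23}=(-\delta,-f)$ and $w_{31}=(\delta,f-1)$ show that $\chi$ is $T^2$-invariant. Also $W\chi=i\delta\chi$, so $W\tilde\psi=\psi$. By (5.5), $E_1\chi=0$, and the fields $Y$ and $W'$ multiply $\chi$ by imaginary constants.

We can therefore choose $c$ so that $E_2\chi=0$. Then $\chi$ is constant on the leaves. We can also choose $\widetilde V=W'+c'W$ with $\widetilde V\chi=0$. Put
$$\mathfrak t_\eta=\operatorname{span}(V_1+\eta\widetilde V,\,V_2).$$

#### Step 2. The zero planes

Let
$$\mathcal B=\{g_{13}=0,\ |g_{11}|=|g_{12}|\}.$$
On $\mathcal B$ we have $|g_{23}|=\sqrt2\,|g_{31}|=\sin\theta$. Let $\mathcal Z$ be the set of planes spanned by radial pairs with $gz\in\mathbb Ce_1$ and $|z^{(1)}|=|z^{(2)}|$. They lie over $\mathcal B$.

If $(\delta,f)=(-1,2)$, put
$$\mathcal B'=\{g_{11}=0,\ |g_{12}|^2=\tfrac23,\ |g_{21}|^2=\tfrac12\}.$$
Otherwise put $\mathcal B'=\emptyset$. The sets $\mathcal B$ and $\mathcal B'$ are disjoint.

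**Lemma 5.4.** *A $T^2$-horizontal plane with $k_0=0$ belongs to $\mathcal Z$ or lies over $\mathcal B'$.*

*Proof.* Put $\mu_P(z)=\sum|z^{(i)}|^2P_i$, and define $\mu_Q$ likewise. By (5.3) and (5.4), the plane is diagonal in a frame $(z_i)$. Some $z_i$ and some $gz_j$ have vanishing third coordinate. Horizontality means that $\mu_P(gz_i)=\mu_Q(z_i)$ for all $i$.

For $\delta=1$, the first component of this equation is $1-|(gz_i)^{(1)}|^2=2|z_i^{(3)}|^2$. Numbering the frame so that $z_1^{(3)}=0$, we get $gz_1\in\mathbb Ce_1$.

For $\delta=-1$, the first component is $|(gz_i)^{(2)}|=|(gz_i)^{(3)}|$. Numbering so that $(gz_1)^{(3)}=0$, we again get $gz_1\in\mathbb Ce_1$. For $i=2,3$, the second component then reads
$$|z_i^{(1)}|^2-|z_i^{(2)}|^2+f|z_i^{(3)}|^2=f/2 .$$
So $z_i^{(3)}=0$ is possible only if $f=2$ and $z_i\in\mathbb Ce_1$. In that case $z_1\perp e_1$ and $\mu_Q(z_1)=0$, which gives $g\in\mathcal B'$. In every other case $z_1^{(3)}=0$.

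Now $\mu_Q(z_1)=P_1$ gives $|z_1^{(1)}|=|z_1^{(2)}|$. Choose unit vectors $n\perp z_1,e_3$ and $n'\perp gz_1,e_3$. For $X=z_2z_2^*-z_3z_3^*$ we have
$$2\big(X(V_1),X(V_2)\big)=X'_{33}\big(P_3-\mu_P(n')\big)-X_{33}\big(Q_3-\mu_Q(n)\big).\tag{5.7}$$
The two vectors on the right are $(\delta-1,f)$ and $(\delta+1,f)$. They are independent, so $X_{33}=X'_{33}=0$ and the pair is radial. ∎

**Lemma 5.5.** *There are a neighbourhood $\mathcal U$ of $\mathcal Z$ and a constant $C$ with the following property. For small $|\eta|$, every $\mathfrak t_\eta$-horizontal plane in $\mathcal U$ has a basis $(\alpha,\beta)$ such that, with $d=k_0(\alpha,\beta)^{1/2}$,*
$$\operatorname{dist}\big((\alpha,\beta),\mathcal R\big)\le Cd,\qquad|\beta(W)|\le C\theta d .$$

*Proof.* Start with a basis close to a radial pair spanning a plane of $\mathcal Z$. All such bases give comparable values of $d$. The first basis vector has simple eigenvalues, close to $0,1,-1$. Let $(z_i)$ be its eigenframe. By the first term of (5.4), the plane has a basis $(\alpha,\beta)$ within $O(d)$ of $(X,Y_{z_1})$, where $X=z_2z_2^*-z_3z_3^*$.

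For $i=2,3$, the third coordinates of $z_i$ and $gz_i$ have modulus close to $1/\sqrt2$. So (5.3) and (5.4) give
$$z_1^{(3)}=O(d),\qquad(gz_1)^{(3)}=O(d).$$
Move the frames $(z_i)$ and $(gz_i)$, and with them $g$, by $O(d)$ to make these two coordinates zero.

Formula (5.7) now holds, and $X(\widetilde V)$ is a linear combination of $X_{33}$ and $X'_{33}$. Horizontality gives a linear system for $X_{33},X'_{33}$ with right side $O(d)$. It is a small perturbation of the invertible system in Lemma 5.4, so both are $O(d)$. Rotating the last two vectors of each frame by $O(d)$ produces a radial pair.

For the second estimate, return to the original $g$ and frame. Let $n$ be a unit multiple of $g^{-1}e_3$ with $|n-e_3|\le\theta$. Then $2\beta(W)=n^*\beta n-e_3^*\beta e_3$. The part $\beta-Y_{z_1}$ contributes $O(\theta d)$. The part $Y_{z_1}$ contributes $3(|z_1^*n|^2-|z_1^*e_3|^2)$. These two moduli are $O(d)$ and differ by at most $\theta$. ∎

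From now on we rescale radial pairs, and these bases, so that $Y$ becomes $\omega$.

#### Step 3. The perturbation

Let $I=[\pi/8,3\pi/8]$. For parameters $\Lambda,M>0$ and $0<r<\pi/24$, choose the following smooth functions of $\theta$.

* The function $s$ is a fixed non-decreasing function of $\theta/r$. It equals $0$ on $[0,r]$ and $1$ on $[2r,\pi/2]$.
* The function $b$ is a multiple of a fixed bump function supported in $I$, with $\int b=\int_0^{\pi/2}s$.
* Put $F(\theta)=\int_0^\theta(s-b)$. It vanishes on $[0,r]$ and equals $\theta-\pi/2$ on $[3\pi/8,\pi/2]$.
* Put $\zeta=M\zeta_1\zeta_2$. Here $\zeta_2$ is a fixed cutoff, equal to $1$ to the left of $I$ and to $0$ to its right. The function $\zeta_1$ vanishes near $0$, and $\zeta_1''\ge0$ is a fixed function of $\theta/r$. It is supported in $[r/2,3r]$, non-decreasing on $[r/2,r]$, and equal to $1$ on $[r,2r]$.

These choices give
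$$0\le\zeta,\zeta'\le\zeta''\le M\ \text{ on }[r/2,r],\qquad|\zeta''|\le CMr\ \text{ on }I.\tag{5.8}$$
Near $\mathcal B$ define
$$h_\varepsilon=h_0+\varepsilon b\tilde\psi\,(d\theta\otimes\omega+\omega\otimes d\theta)-\varepsilon^2\zeta\psi^2\,\omega\otimes\omega,$$
$$U=W+\varepsilon F\psi E_2,\qquad\tilde h^{-1}=h_\varepsilon^{-1}+\Lambda U\otimes U .$$
The $\varepsilon$-terms vanish for $\theta\le r/2$. They are smooth at $\theta=\pi/2$, because there
$$F\psi=-\frac{\arcsin|g_{33}|}{|g_{33}|}\operatorname{Im}(g_{33}\chi').$$
Multiply them by a cutoff that equals $1$ near $\mathcal B$, has small support, and is invariant under all diagonal left and right multiplications. Then $\tilde h$ is a smooth metric on $G$, invariant under $T^2$ and $\widetilde V$.

On an invariant neighbourhood $\Omega'$ of $\mathcal B'$, whose closure misses $\mathcal B$, we have $\tilde h^{-1}=h_0^{-1}+\Lambda W\otimes W$. There $k_{\tilde h}\ge k_0$, and $W'$ is Killing.

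**Proposition 5.6.** *The parameters can be chosen so that the following holds for all small $|\eta|$. Every $\mathfrak t_\eta$-horizontal plane outside $\Omega'$ has positive $\tilde h$-curvature, unless $k_0$ vanishes on it and it is spanned by a radial pair with $\theta\le r$ or $\psi=0$.*

*Proof.* Let $\kappa_\varepsilon$ be the lower bound (5.2) for $(h_\varepsilon,U)$, and write
$$\kappa_\varepsilon=k_0+\varepsilon\kappa^{(1)}+\varepsilon^2\kappa^{(2)}+\varepsilon^3\kappa^{(3)}_\varepsilon .$$
All coefficients are smooth functions of the pair of covectors. Below, constants $C_i$ are independent of all parameters. Constants in $O(\cdot)$ may depend on $\Lambda,M,r$, but not on $\varepsilon$ or $\eta$.

We compute on the leaves near $\mathcal B$. The function $|\psi|$ extends along the geodesics (5.5) to radial pairs with $\theta=\pi/2$, and the conclusions hold there by continuity.

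*(a) Radial pairs with $\psi=0$.* Call this set $\mathcal R^0$. On a leaf with $\psi=0$, the differentials of $\tilde\psi$ and $\psi^2$ vanish. By (5.6), the leaf is totally geodesic for $h_\varepsilon$. In coordinates dual to $E_1,E_2$, its metric is
$$(1-\varepsilon^2b^2)\,d\theta^2+(dy\pm\varepsilon b\,d\theta)^2,$$
which is flat.

Moreover, $S=\frac12\mathcal L_Uh_\varepsilon$ restricts to zero on the leaf, and $d\theta(U)=\omega(U)=0$. So the leaf is a totally geodesic flat in the space $G\times\mathbb R$ of Lemma 5.2, and the lifted vectors are tangent to it. By Lemma 5.3, $\kappa_\varepsilon$ and its differential vanish on $\mathcal R^0$ for every $\varepsilon$. The same argument applies to $k_{h_\varepsilon}$.

The flow of $W$ rotates $\chi$ at unit speed. Hence every radial pair under consideration lies within $O(|\psi|)$ of $\mathcal R^0$.

*(b) General radial pairs.* On any leaf, to first order in $\varepsilon$,
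$$S(E_1,E_1)=S(E_2,E_2)=0,\qquad S(E_1,E_2)=\tfrac\varepsilon2(F'+b)\psi=\tfrac\varepsilon2s\psi .$$
Consequently, to first order,
$$d^\nabla S(E_1,E_2,E_1)=\tfrac\varepsilon2s'\psi,\qquad d^\nabla S(E_1,E_2,E_2)=0,\qquad N=-\varepsilon F\psi E_1.\tag{5.9}$$
The leaf has Gauss curvature $\frac12\varepsilon^2\zeta''\psi^2+O(\varepsilon^3)$. By (5.6), $\mathrm{II}(E_1,E_1)=0$ and $\mathrm{II}=O(\varepsilon)$. So the Gauss equation adds only a non-negative term of order $\varepsilon^2$. Since $s'F\ge0$, formula (5.2) gives
$$\kappa^{(1)}=0,\qquad\kappa^{(2)}\ge\big(\tfrac12\zeta''+\tfrac\Lambda4s^2\big)\psi^2\qquad\text{on }\mathcal R.\tag{5.10}$$

*(c) Planes in $\mathcal U$ with $\theta\ge r$.* Take the basis $(\alpha,\beta)$ of Lemma 5.5 and a radial pair within $O(d)$ of it. We evaluate $\theta$ and $\psi$ at that pair.

For $r/2\le\theta\le3\pi/8$, we may take the radial pair at the same point, because $\mathcal R$ is locally a smooth section there. Over $I$, the constant in the distance bound does not depend on $r$. Once $r$ is fixed, we shrink $\mathcal U$ so that the cutoff plays no role.

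Let $k^{(1)}$ be the first variation of $k_{h_\varepsilon}$. It is supported over $I$, and it depends on the parameters only through the bounded factor in $b$. It vanishes on $\mathcal R$, and its differential vanishes on $\mathcal R^0$. Hence
$$|k^{(1)}|\le C_1\mathbf 1_I\,d|\psi|+O(d^2).$$
Since $\alpha(W),\beta(W)=O(d)$, formulas (5.2) and (5.9) give
$$\kappa^{(1)}=k^{(1)}+\Lambda s'\psi\,\beta(W)+O(d^2).$$
The function $s'$ is supported in $[r,2r]$ and is bounded by a constant times $1/r$. This factor is cancelled by the estimate $|\beta(W)|\le C\theta d$. Thus
$$|\kappa^{(1)}|\le C_2\big(\mathbf 1_I+\Lambda\mathbf 1_{[r,2r]}\big)d|\psi|+O(d^2).$$

By (a), $\kappa^{(2)}$ differs from its value at the radial pair by $O(d|\psi|+d^2)$, and $\kappa^{(3)}_\varepsilon=O(d^2+\psi^2)$. Using (5.10) and completing the square, we obtain
$$\kappa_\varepsilon\ge\tfrac34d^2+\varepsilon^2\varpi(\theta)\psi^2-O\big(\varepsilon(d^2+\varepsilon^2\psi^2)\big),$$
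where
$$\varpi=\tfrac12\zeta''+\tfrac\Lambda4s^2-C_2^2\big(\mathbf 1_I+\Lambda^2\mathbf 1_{[r,2r]}\big).$$

Choose $\Lambda=4C_2^2+8$ and $M=2C_2^2\Lambda^2+2$. Then use (5.8) to choose $r$ with $|\zeta''|\le2$ on $I$. This gives $\varpi\ge1$ on $[r,\pi/2]$. For small $\varepsilon>0$ we conclude that
$$\kappa_\varepsilon\ge\tfrac12(d^2+\varepsilon^2\psi^2).$$

*(d) Planes in $\mathcal U$ with $\theta\le r$.* For $\theta\le r/2$ we have $\kappa_\varepsilon=k_0$. On $[r/2,r]$, only the $\zeta$-term is present. There $\kappa_\varepsilon$ is a smooth function of $(\alpha,\beta)$ and of the jet $J=\varepsilon^2(\zeta,\zeta',\zeta'')$ at the base point. It equals $k_0$ for $J=0$.

The argument of (a) applies to any function $\zeta$. So for each small $J$, this function vanishes to second order on $\mathcal R^0$. By the computation in (b), its part linear in $J$ equals $\frac12\varepsilon^2\zeta''\psi^2$ on $\mathcal R$. Therefore
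$$\kappa_\varepsilon\ge d^2+\tfrac12\varepsilon^2\zeta''\psi^2-O\big(|J|(d^2+d|\psi|)+|J|^2\psi^2\big).$$
By (5.8), $|J|^2\le3M\varepsilon^4\zeta''$. Completing the square gives $\kappa_\varepsilon\ge\frac12d^2$ for small $\varepsilon$.

*(e) The remaining planes.* By Lemma 5.4 and compactness, $k_0$ has a positive lower bound on the $\mathfrak t_\eta$-horizontal planes outside $\mathcal U$ and $\Omega'$. The bound is uniform for small $|\eta|$. Since $\kappa_\varepsilon\to k_0$ uniformly, these planes stay positively curved for small $\varepsilon$.

Finally, $d=0$ means that the basis is a radial pair, by Lemma 5.5. ∎

#### Step 4. Tilting

By Proposition 5.6 and Lemma 5.4, the $T^2$-horizontal planes of non-positive $\tilde h$-curvature lie over $\mathcal B\cup\mathcal B'$. None lies over a point of $\mathcal B$ with $\theta=\pi/4$ and $\chi=i$.

Choose a smooth function $0\le\tau(\theta)\le1/\sqrt2$ that vanishes near $0$ and equals $1/\sqrt2$ for $\theta\ge\pi/8$. Near $\mathcal B$ put
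$$\Xi=g_{33}-i\,\tau(\theta)\,\overline{\chi'} .$$
This function is smooth and has weight $w_{33}=(-1,0)$. It vanishes exactly where $\theta=\pi/4$ and $\chi=i$.

Every radial pair satisfies
$$Y_z(V_1+\eta\widetilde V)=\tfrac32\big(|(gz)^{(2)}|^2+\eta\big).$$
So no radial pair is $\mathfrak t_\eta$-horizontal for $\eta>0$. By Proposition 5.6, both hypotheses of Lemma 5.1 hold on a neighbourhood of $\mathcal B$ with the zeros of $\Xi$ removed.

It remains to treat $\Omega'$ when $(\delta,f)=(-1,2)$. There we use the Killing field $W'$ and the function $\overline{g_{12}g_{21}}$. This function has weight $(-1,0)$ and no zeros near $\mathcal B'$. By (5.3) and (5.4), every plane with $k_0=0$ contains some $Y_z$ with $(gz)^{(3)}=0$. Since all $Q_j$ now have first coordinate zero,
$$Y_z(V_1+\eta W')=\tfrac32\big(|(gz)^{(2)}|^2+\eta\big)>0\qquad\text{for }\eta>0 .$$
So the hypotheses also hold near $\mathcal B'$. Applying Lemma 5.1 to the disjoint union of the two open sets proves Theorem B. ∎
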